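# Near-Optimal Caching Against Any Distribution

Claude

*Autonomous unpublished manuscript*

**Abstract.** A cache serves requests that come, together with any predictions or other side information, from an arbitrary stochastic process whose future can be sampled given its past. The benchmark is the best online policy. We give a polynomial-time approximation scheme for unit weights, and more generally for any bounded ratio of weights. The best previous ratio, even for Markov paging, was 2. For arbitrary weights we give constant-factor approximations, in polynomial time for Markov chains and in quasi-polynomial time for every process. The best previous ratio in both settings was O(log k).

## 1. Introduction

Chawla and Christou [CC] show that weighted caching has a constant competitive ratio when independent Poisson requests come with exact predictions of their next arrivals. This raises a general question: given *any* stochastic model of requests and predictions, how well can an efficient algorithm use it?

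For general models the offline optimum is out of reach, since an $\Omega(\log k)$ gap remains even with perfect predictions [JPS]. The standard benchmark is then the best online policy [KPR]. The known exact algorithms for it take exponential time.

### Model

There are $n$ pages with weights $w_p\in[1,W]$, and a cache of size $1\le k<n$. Put $r=n-k$.

At each time $t=1,\dots,T$ a *signal* $\xi_t$ arrives. It is a string of polynomial length that names the requested page $\sigma_t$. It may also carry other information, such as a time stamp or a noisy prediction. The signals have an arbitrary joint distribution, unaffected by the algorithm.

The algorithm knows $T$ and has a *sampler* that draws $\xi_{t+1}$ conditionally on any possible history $\xi_1,\dots,\xi_t$. Markov chains have efficient samplers, as does the perfect-prediction model of [CC] after time is discretized. Running times count sampler calls and elementary random draws as unit cost, and suppress polynomial factors in the bit length of the input.

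A *hole* is a page outside the cache. After seeing $\xi_1,\dots,\xi_t$, a policy chooses a hole set $Z_t$ with $|Z_t|\ge r$ and $\sigma_t\notin Z_t$. The initial set $Z_0$ has size $r$. The policy pays $\sum_t w(Z_t\setminus Z_{t-1})$. Let OPT be the minimum expected cost of an online policy.

Charging for fetches instead of evictions changes any policy's cost by at most $kW$. For unit weights, Theorem 1 holds unchanged for the number of misses.

### Best previous results

**Unit weights.** Karlin, Phillips and Raghavan [KPR] gave an $O(1)$-approximation for Markov chains. Lund, Phillips and Reingold [LPR] obtained 4, for any source whose pairwise next-request probabilities can be computed. Pabbaraju and Vakilian [PV] improved the analysis to 2, and Vakilian [V] showed that this analysis is tight. The ratio 2 is the best known in polynomial time; see also [CT].

**Arbitrary weights.** A constant ratio is known for requests that are independent across time [FNT]. For correlated requests, even from a Markov chain, I know of no weight-independent bound better than the worst-case $O(\log k)$ of Bansal, Buchbinder and Naor [BBN]. Perfect predictions give $O(\log\log W)$ [BCKPV].

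**General methods.** Coester and Tudose [CT] find near-optimal policies for Markov task systems, in time polynomial in the number of configurations, which is $\binom nk$ here. Recursive gradient methods for multistage programs [CCG, ZJ] achieve additive error $\varepsilon T$. That is uninformative when the miss rate is small.

### New results

All algorithms below are online and randomized, and $0<\varepsilon\le 1/4$.

**Theorem 1 (approximation scheme).** For every signal process, expected cost at most $(1+\varepsilon)\,\mathrm{OPT}$ is achievable in time $(nT)^{2^{O(W/\varepsilon)}}$. In particular, Markov paging has a polynomial-time approximation scheme.

**Theorem 2 (arbitrary weights).** For every signal process, each of the following is achievable in time $(nT/\varepsilon)^{O(\varepsilon^{-2}\log(\min\{W,T\}/\varepsilon))}$:

* (a) expected cost at most $(9+\varepsilon)\,\mathrm{OPT}+O(kW)$;
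* (b) expected cost at most $(1+\varepsilon)\,\mathrm{OPT}+O(W)$, using $O(\varepsilon^{-1}\log(nT))$ extra cache slots.

**Theorem 3 (weighted Markov paging).** Suppose the signals are the states of an explicitly given rational Markov chain, each state labelled by a page. Then expected cost $O(\mathrm{OPT})+O(nW)$ is achievable in time polynomial in $T$ and the input length.

These are complexity results, and the exponents in Theorems 1 and 2 are impractical. Unlike in [LPR], the time per request also depends on $T$. On an infinite sequence one can restart every $T$ steps, adding $O(nW/T)$ to the cost per request. I do not obtain an approximation scheme for unbounded weights without extra slots, or a polynomial-time version of Theorem 2 for unbounded weights.

### Approach and credit

Section 3 solves the fractional problem. It runs logarithmically many rounds of an online multiplicative-update algorithm, each warm-started from the previous round on a sampled future. A counter keeps the nested simulation polynomial for bounded $W$.

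Section 5 shows that some near-optimal integral policy stays within constant expected distance of a rounding of this fractional policy. A search of constant depth then matches its cost. Section 6 proves Theorem 3 independently, through an ex-ante relaxation.

Multiplicative updates and rounding by weight classes come from [BBN], and phases are classical. Recursive evaluation of iterates on sampled futures appears in [CCG, ZJ]. I also use sparse sampling [KMN], the round-or-cut method [CFLP], and the idea of an ex-ante relaxation for caching [CC]. Estimating an algorithm's own marginals by simulation is standard in online contention resolution.

## 2. Preliminaries

A *fractional policy* chooses online vectors $x_t\in[0,1]^n$ with $\sum_p x_t(p)\ge r$ and $x_t(\sigma_t)=0$. We identify sets with their indicator vectors and put $x_0=Z_0$. The cost is
$$\sum_{t,p}w_p\,(x_t(p)-x_{t-1}(p))^+ .$$
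Let $\mathrm{LP}\le\mathrm{OPT}$ be the minimum expected cost. Randomization lowers neither optimum, since the coins can be fixed. Skipping an intermediate state never increases cost.

A policy is *lazy* if its total mass is always exactly $r$ and only coordinate $\sigma_t$ decreases at time $t$. Any policy $x$ can be made lazy online: set coordinate $\sigma_t$ to zero, then raise other coordinates, never raising one above $x_t(p)$, until the sum is $r$. Between two requests to $p$, the lazy coordinate rises by no more than the total increase of $x(p)$. So the cost does not increase. Raising greedily preserves integrality, and also preserves multiples of $1/m$.

In Sections 3–5 we wait for the first miss and condition on the history up to that point. Thus we may assume $\sigma_1\in Z_0$, so $\mathrm{OPT}\ge\mathrm{LP}\ge1$.

## 3. The fractional problem

**Theorem 4.** For $0<\eta\le1/10$, there is a randomized fractional policy with expected cost $(1+O(\eta))\,\mathrm{LP}$ and running time $(nTW/\eta)^{O(\eta^{-2}\log(W/\eta))}$.

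### 3.1 Windows

Split the requests greedily into *phases*, which are maximal runs containing at most $k$ distinct pages. Let $P_j$ be the set of pages in phase $j$. Put $H=\lceil W/\eta\rceil$ and choose $j_0$ uniformly from $\{1,\dots,H\}$.

Whenever phase $j+1$ begins and $j\equiv j_0\pmod H$, insert an extra step that requests all of $P_j$. This step comes after the new signal is seen and before its request is served. It counts as part of phase $j$, and it forces the state to be $[n]\setminus P_j$.

An optimal fractional policy in state $x$ can visit this state and return at cost at most $2W\sum_{p\in P_j}x(p)$, because
$$\sum_{p\notin P_j}(1-x(p))\le\sum_{p\in P_j}x(p).$$
All the mass on $P_j$ was evicted during phase $j$. So the extra steps add at most $2\eta\,\mathrm{LP}$ in expectation.

The extra steps cut time into *windows*. A window has at most $H$ phases and $T+1$ steps. It starts from a known integral state with a miss, and its last step is recognizable when it occurs.

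Condition on $j_0$ and on the signals up to the first step of a window. Let $x^*$ be the modified optimal policy in this window, and let $L\ge1$ be its conditional expected cost. It suffices to serve the window at expected cost $(1+O(\eta))L$.

### 3.2 The algorithm in a window

Set
$$\gamma=\eta^2,\qquad u_0=\frac{\eta^2}{nW(T+1)},\qquad K=\left\lceil\eta^{-2}\ln\frac2{u_0}\right\rceil,\qquad f(N)=u_0\left(1+\frac\gamma W\right)^N .$$
Define three integers:

* $\bar N$ is the least integer with $f(\bar N)\ge1$.
* $B_-$ is the least integer with $(1+\gamma/W)^{-B_-}\le\eta/H$.
* $B_+=\lceil (B_-+\bar N/K)/\eta\rceil$.

Then $\bar N\le3WK$ and $B_+=(W/\eta)^{O(1)}$.

At step $t$, a page is *absent* if it was an initial hole of the window and has not been requested in the window. It is *stale* if it has not been requested in the current phase. Both definitions take step $t$ itself into account.

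At each step $s$, a *token* $(p,s)$ is born for every page $p$. It represents evicting $p$ at step $s$. It is *live* at step $t\ge s$ if $p$ is not requested in steps $s,\dots,t$.

We run $K$ *rounds* side by side. Round $i$ has a counter $N^i$, reset to zero at the start of each phase. Put $N^0=0$. Each round *activates* each token once, giving it an initial value, and may later increase that value. The round's current vector has $x^i(p)=1$ for absent pages, and otherwise
$$x^i(p)=\min\Bigl\{1,\ f(N^i)\,\mathbf 1[p\text{ stale}]+\text{total value of the activated live tokens of }p\Bigr\}.$$
Requested pages therefore have mass zero. Call $p$ *saturated* if $x^i(p)=1$.

At step $t$, process the rounds in the order $i=1,\dots,K$:

1. Set $N^i\leftarrow\max\{N^i,\,N^{i-1}-B_-\}$.
2. While $\sum_p x^i(p)<r$ and $N^i<N^{i-1}+B_+$, perform a *tick*:
   * multiply each activated live token of each unsaturated page $p$ by $1+\gamma/w_p$;
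   * increase $N^i$ by one;
   * activate all tokens born so far that are not yet activated.
3. Record the current vector as $x^i_t$. If this is the last step of the window, activate all remaining tokens.

**Activation.** In round 1, the initial value is $u_0$. In round $i\ge2$, make one *copy* of the current state of rounds $1,\dots,i-1$, which have already finished step $t$. Run the copy to the end of the window with fresh sampled signals and fresh coins. Each token being activated gets $1-\eta$ times its final round-$(i-1)$ value in the copy. At the last step no simulation is needed.

**Output.** Play, coordinatewise,
$$x_t=\min\Bigl\{1,\ \frac1{(1-\eta)K}\sum_{i=1}^K x^i_t\Bigr\}.\tag{1}$$

Only tokens of value below 1 are multiplied, so all values stay below 2. If $N^i=\bar N$, all stale pages are saturated. There are at least $r$ of them, so no tick occurs. Hence $N^i\le\bar N$ always.

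### 3.3 Feasibility

After each step,
$$-B_-\le N^i-N^{i-1}\le B_+\qquad(1\le i\le K).\tag{2}$$
Line 1 gives the lower bound. The upper bound follows from the loop condition, since counters never decrease within a phase.

If $\sum_p x^i_t(p)<r$, the upper bound in (2) is an equality. Suppose this happens for $b$ rounds. Summing over $i$ gives $bB_+-KB_-\le N^K\le\bar N$, so $b\le\eta K$.

Thus (1) dominates the average of the feasible vectors $x^i_t$. It vanishes on requested pages, so it is feasible.

### 3.4 Cost

The analysis rests on the following property.

> **Resampling identity.** Conditional on the signals up to step $s$, the initial value of token $(p,s)$ in round $i+1$ has the same distribution as $1-\eta$ times its final value in round $i$.

To see this, condition on everything that has happened just before round $i+1$ activates the token. This includes the signals up to step $s$. Rounds $1,\dots,i$ never consult later rounds. So their copy and their real continuation have the same conditional law. Averaging proves the identity.

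Let $U_i$ be the sum over tokens $(p,s)$ of $w_p$ times the initial value in round $i$. Define $V_i$ in the same way with final values. Note that $U_1\le\eta^2$.

For a tick, let $D$ be $r$ minus the number of pages saturated just before it. Put
$$Y_i=\gamma\sum_{\text{ticks of round }i}D .$$

**Step 1: bounding the cost in terms of the $Y_i$.** Before a tick, the unsaturated pages have total mass less than $D$. Apart from activations, the tick increases each term making up the mass of such a page $p$ by at most a $\gamma/w_p$ fraction. The total weighted increase is at most $\gamma D$. In particular, $V_i\le U_i+Y_i$.

The resampling identity now gives $\mathbb E U_{i+1}\le(1-\eta)\,\mathbb E(U_i+Y_i)$. Summing over $i$,
$$\eta\sum_i\mathbb E(U_i+Y_i)\le\eta^2+\sum_i\mathbb E Y_i.\tag{3}$$

Let $c_i$ be the cost of the sequence $(x^i_t)$ from the window's initial state, and put $c_0=0$. We claim that
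$$c_i\le U_i+Y_i+\eta^2+2\eta\,c_{i-1}.\tag{4}$$
Activations cost at most $U_i$, and the rest of the ticks cost at most $Y_i$. Starting a phase costs at most $nWu_0$, for a total of at most $\eta^2$.

It remains to account for line 1. Fix a phase and a page $p$ that is stale but not absent during an initial part of the phase, ending at step $t$. During that part, line 1 raises $f(N^i)$ by a total of at most $(\eta/H)f(N^{i-1})$, where $N^{i-1}$ is taken at the end of step $t$.

Since $f(\bar N)\le2$, this is at most $(2\eta/H)\,x^{i-1}_t(p)$. As $p$ is not absent, round $i-1$ has paid at least $w_p\,x^{i-1}_t(p)$ for $p$. Summing over pages and over at most $H$ phases proves (4).

**Step 2: bounding the $Y_i$ in terms of $L$.** Put $u^*_{p,s}=(x^*_s(p)-x^*_{s-1}(p))^+$. This is determined by the signals up to step $s$, and $\mathbb E\sum_{p,s} w_pu^*_{p,s}=L$.

At any tick, $x^*$ has mass at least $D$ on the unsaturated pages. These pages are not absent. So $D$ is at most the sum of $u^*_{p,s}$ over their live tokens.

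After its birth, a token is unactivated for at most one tick. If token $(p,s)$ is multiplied $m_{p,s}$ times in round $i$, it follows that
$$Y_i\le\gamma\sum_{p,s}u^*_{p,s}(m_{p,s}+1).$$
Using $\ln(1+\gamma/w_p)\ge\gamma/((1+\gamma)w_p)$ and $w_p\ge1$, we get
$$Y_i\le\sum_{p,s}w_pu^*_{p,s}\left[(1+\gamma)\ln\frac{\mathrm{final}_i(p,s)}{\mathrm{initial}_i(p,s)}+\gamma\right].$$

Take expectations and sum over $i$. By the resampling identity the logarithms telescope, with a loss of $\ln\frac1{1-\eta}$ per round. This is where we use that $x^*$ is online. We obtain
$$\sum_i\mathbb E Y_i\le L\left[(1+\gamma)\Bigl(\ln\frac2{u_0}+K\ln\frac1{1-\eta}\Bigr)+\gamma K\right]\le(1+O(\eta))\,\eta KL.\tag{5}$$

Since $L\ge1$, inequalities (3)–(5) give $\sum_i\mathbb E c_i\le(1+O(\eta))KL$. The output (1) costs at most $\sum_i c_i/((1-\eta)K)$, which proves the cost bound.

### 3.5 Running time

Label a tick of round $i$ in the $j$-th phase of the window by $(i,a)$, where
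$$a=(j-1)\bar N+N^i-iB_+$$
and $N^i$ is the value after the increment. Within one run, real or copied, the values $a$ of a given round strictly increase. So the labels in a run are distinct. All values $a$ lie in a range of $R=H\bar N+KB_+$ integers, and $1\le R/K\le(W/\eta)^{O(1)}$.

Suppose tick $(i,a)$ launches a copy. By (2) and the loop condition, at that moment
$$N^{i'}\ge N^i-(i-i')B_+\qquad\text{for all }i'<i.$$
Hence every tick performed by the copy has a label $(i',a')$ with $i'<i$ and $a'>a$.

Along a chain of nested copies, therefore, the rounds strictly decrease and the values $a$ strictly increase. A copy is determined by its chain of labels. That chain is determined by a subset of $[K]$ and a set of at most $K$ values of $a$. The number of copies is thus at most
$$2^K\sum_{d\le K}\binom Rd\le\left(\frac{2eR}K\right)^K=(W/\eta)^{O(K)} .$$

Each copy does $\mathrm{poly}(n,T,W/\eta)$ work of its own. Every token value is a product of $O(KH\bar N)$ given factors, so the numbers have polynomial length. Substituting the value of $K$ proves Theorem 4. ∎

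## 4. Two roundings, and the proof of Theorem 2

The first rounding is a finite version of the one in [BBN].

**Lemma 5.** For $0<\beta\le1$, a fractional policy of cost $c$ can be converted online, in time $\mathrm{poly}(n,T,1/\beta)$, into a lazy integral policy of expected cost at most
$$\min\{9(1+\beta)c+4kW,\ 18Wc\}.$$

*Proof.* Make the policy lazy and put $m=\lceil n/\beta\rceil$. Replace each coordinate $x$ by $\min\{1,\lfloor(1+\beta)mx\rfloor/m\}$. This is feasible: if $r-D$ coordinates become 1, with $D\ge1$, the others sum to at least $(1+\beta)D-n/m\ge D$. Make the result lazy again and call it $\tilde x$. Its cost is $\tilde c\le(1+\beta)c$.

Maintain $m$ sets, with page $p$ in exactly $m\tilde x(p)$ of them. Class $j$ consists of the pages with weight in $(2^{j-1},2^j]$. Give each class $m$ times its total mass in *slots*. Deal the slots cyclically to the $m$ sets, from the heaviest class to the lightest. We maintain that each set has as many pages of each class as it has slots of that class. At the end of a step, each set then has $r$ pages.

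Process changes in units of $1/m$. Let $p$ be in class $j$.

* If $\tilde x(p)$ increases, a set $X$ with the fewest class-$j$ pages gains a slot. If $p\notin X$, add $p$. Otherwise take a set $X'$ without $p$. It contains a class-$j$ page outside $X$. Move that page to $X$ and add $p$ to $X'$.
* If $\tilde x(p)$ decreases, a set $X$ with the most class-$j$ pages loses a slot. If $p\in X$, remove it. Otherwise take a set $X'$ containing $p$. Some class-$j$ page of $X$ is outside $X'$. Move that page to $X'$ and remove $p$ from $X'$.

In both cases the slots of each lighter class shift by one. This either changes nothing, or transfers a slot from a set with more pages of that class to a set with fewer. Moving one page repairs it. The lighter classes cost less than $2^j$ in total.

Summed over the sets, a unit increase thus costs at most $5w_p$ and a unit decrease at most $4w_p$. The total weighted decrease of $\tilde x$ is at most $\tilde c+kW$, and also at most $W\tilde c$. Follow one uniformly random set, and make it lazy. ∎

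For the second rounding, let $g(x)=x+\varepsilon x(1-x)$, applied coordinatewise. On $[0,1]$ this function is increasing and $(1+\varepsilon)$-Lipschitz, and it fixes 0 and 1. Draw independent uniform thresholds $\theta_p\in[0,1)$ once, and put
$$\mathcal R(y)=\{p:\theta_p<y(p)\}.$$
Write $\mathbb E_\theta$ for expectation over the thresholds with everything else fixed.

**Lemma 6.** Let $x\in[0,1]^n$ have sum $r$. Let $y=g(x)+e\le1$, where $e\ge0$ has sum $\Delta$. Then
$$\mathbb E_\theta\exp\Bigl(\tfrac\varepsilon2\bigl(r-|\mathcal R(y)|\bigr)\Bigr)\le\exp(-\varepsilon\Delta/4).$$

*Proof.* Put $\lambda=\varepsilon/2$ and $V=\sum_p x(p)(1-x(p))$. The mean of $|\mathcal R(y)|$ is $r+\varepsilon V+\Delta$. Its variance is at most $\sum_p y(p)(1-x(p))\le2V+\Delta$.

A Bernoulli variable $X$ satisfies $\mathbb E\exp(-\lambda(X-\mathbb EX))\le\exp(\lambda^2\operatorname{Var}X)$. By independence, the logarithm of the left side is at most
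$$\lambda^2(2V+\Delta)-\lambda(\varepsilon V+\Delta)=-\lambda(1-\lambda)\Delta\le-\varepsilon\Delta/4.\qquad∎$$

For a lazy fractional policy $x$, define $S_t=\mathcal R(g(x_t))$. Then $S_0=Z_0$ and $\sigma_t\notin S_t$. The expected cost of $(S_t)$ is at most $1+\varepsilon$ times that of $x$. The set $S_t$ may be too small, but Lemma 6 with $e=0$ gives
$$\Pr_\theta\bigl[r-|S_t|\ge a\bigr]\le\exp(-\varepsilon a/2).\tag{6}$$

**Proof of Theorem 2.** Raise all weights below $W/T$ to $W/T$. A lazy policy makes at most $T$ evictions, so OPT grows by at most $W$. The ratio of weights is now at most $\min\{W,T\}$. Rescale and apply Theorem 4.

Lemma 5 gives (a). For (b), allow $a=\lceil(2/\varepsilon)\ln(nT)\rceil$ extra slots. Use the hole set $S_t$ when $|S_t|\ge r-a$, and $[n]\setminus\{\sigma_t\}$ otherwise. By (6), the exceptional steps add at most $W$ in expectation. Finally, rescale $\varepsilon$. ∎

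## 5. Proof of Theorem 1

Let $x$ be a lazy policy from Theorem 4 with expected cost at most $(1+\varepsilon)\mathrm{LP}$, and let $S_t=\mathcal R(g(x_t))$. We do not need LP to be close to OPT. We use $S_t$ only to locate a good integral policy.

### 5.1 A good integral policy stays close to $S_t$

**Lemma 7.** There is a number $D^*=2^{O(W/\varepsilon)}$, depending only on $W$ and $\varepsilon$, and an integral online policy $Z'$ of expected cost $(1+O(\varepsilon))\mathrm{OPT}$, such that
$$\mathbb E_\theta|Z'_t\triangle S_t|\le D^*$$
for every $t$ and every outcome of the signals and of $x$. The policy $Z'$ may use $x$ and $\theta$, and it need not be efficient.

The idea is to follow an optimal policy $z$ while it is near $x$. When it is far from $x$, we follow $S_t$ and cheaply borrow a few of the many holes that $z$ has elsewhere.

*Proof.* Let $z$ be a lazy deterministic optimal integral policy. Define
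$$v_t(p)=z_t(p)(1-x_t(p)),\qquad d_t=\|v_t\|_1=\tfrac12\|x_t-z_t\|_1,\qquad \mu_t=x_{t-1}(\sigma_t)+z_{t-1}(\sigma_t).$$
By laziness,
$$|d_t-d_{t-1}|\le\mu_t\le2,\qquad\|v_t-v_{t-1}\|_1\le2\mu_t,\qquad\mathbb E\sum_t\mu_t\le3\,\mathrm{OPT}.$$
Put $\Delta=\lceil(4/\varepsilon)\ln(W/\varepsilon)\rceil$, $D_0=\lceil\Delta W/\varepsilon\rceil$ and $J=\lceil W/\varepsilon\rceil$.

**Choosing a scale.** Consider $D\in\{D_0,2D_0,\dots,2^{J-1}D_0\}$. Call time $t$ *near* if $d_t\le D$ and *far* if $d_t\ge2D$. Otherwise give it the type of time $t-1$. Time 0 is near. A *switch* occurs at $t$ if the type changes, and then $d_t\le2D+2\le3D$.

Each switch requires a separate crossing of $[D,2D]$. These $J$ intervals have disjoint interiors, and the total variation of $d_t$ is at most $\sum_t\mu_t$. So we can fix $D$ such that
$$WD\cdot\mathbb E[\text{number of switches}]\le3\varepsilon\,\mathrm{OPT}.\tag{7}$$
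Give the step from $t-1$ to $t$ the type of time $t-1$. Write $\mathrm{near}(\cdot)$ and $\mathrm{far}(\cdot)$ for a policy's expected cost on steps of each type.

**On far steps, $x$ is almost as cheap as $z$.** Playing $x_t$ at near times and $z_t$ at far times is an online fractional policy. Each switch adds at most $3WD$. By (7),
$$\mathrm{LP}\le\mathrm{near}(x)+\mathrm{far}(z)+9\varepsilon\,\mathrm{OPT}.$$
Since $\mathrm{near}(x)+\mathrm{far}(x)\le(1+\varepsilon)\mathrm{LP}$, it follows that
$$\mathrm{far}(x)\le\mathrm{far}(z)+10\varepsilon\,\mathrm{OPT}.\tag{8}$$

**On far steps, $x$ can be rounded with little loss.** Define
$$e_t=\frac{\Delta\,v_t}{\max\{d_t,D/2\}},\qquad y_t=g(x_t)+e_t,\qquad P_t=\mathcal R(y_t)\supseteq S_t .$$
We have $y_t(\sigma_t)=0$. Also $y_t\le1$, because $2\Delta/D\le1/2$.

In any norm, the map $v\mapsto v/\max\{\|v\|,c\}$ is $(2/c)$-Lipschitz. Hence $\|e_t-e_{t-1}\|_1\le8\varepsilon\mu_t/W$, and so $\|y_t-y_{t-1}\|_1\le5\mu_t$. The expected cost of $P$ in step $t$ is at most $1+\varepsilon$ times that of $x$, plus $8\varepsilon\mu_t$.

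To make $P_t$ feasible, add a set $F_t\subseteq z_t\setminus P_t$ of size $(r-|P_t|)^+$, keeping as much of $F_{t-1}$ as possible. Put $G_t=P_t\cup F_t$.

The set $G_{t-1}$ has at least $r$ pages. After deleting $P_{t-1}\setminus P_t$ and $z_{t-1}\setminus z_t$ from it, what remains lies in $P_t\cup(F_{t-1}\cap z_t)$. Therefore
$$|F_t\setminus F_{t-1}|\le\bigl(|P_{t-1}\setminus P_t|+\mu_t\bigr)\,\mathbf 1[|P_t|<r].$$

In a far step, $d_t\ge D-2\ge D/2$, so $\|e_t\|_1=\Delta$. Lemma 6 then gives $\Pr_\theta[|P_t|\le r]\le\varepsilon/W$. For each page $p$, the event $|P_t|<r$ implies $|P_t\setminus\{p\}|<r$. The latter event is independent of $\theta_p$ and implies $|P_t|\le r$. Consequently,
$$\mathbb E_\theta\,w(F_t\setminus F_{t-1})\le\varepsilon\bigl(\|y_t-y_{t-1}\|_1+\mu_t\bigr)\le6\varepsilon\mu_t .$$
Together with (8), this gives $\mathrm{far}(G)\le\mathrm{far}(z)+O(\varepsilon)\mathrm{OPT}$.

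**Combining.** Let $Z'_t=z_t$ at near times and $Z'_t=G_t$ at far times. By the Lipschitz bound on $g$ and by (6),
$$\mathbb E_\theta|S_t\triangle z_t|\le3d_t,\qquad\mathbb E_\theta|G_t\triangle S_t|\le\Delta+2/\varepsilon\le D.$$
Switch times do not depend on $\theta$, so each switch adds at most $10WD$ in expectation. By (7), the expected cost of $Z'$ is at most
$$\mathrm{near}(z)+\mathrm{far}(G)+30\varepsilon\,\mathrm{OPT}\le(1+O(\varepsilon))\mathrm{OPT}.$$
Near times have $d_t<2D$, so $\mathbb E_\theta|Z'_t\triangle S_t|\le6D$ at all times. Take $D^*=6\cdot2^JD_0$. ∎

### 5.2 Segments with boundedly many decisions

Let $A$ be the lazy integral policy obtained from $x$ by Lemma 5 with $\beta=1$, independently of $\theta$. Put
$$\nu_t=x_{t-1}(\sigma_t)+\mathbf 1[\sigma_t\in A_{t-1}],\qquad M=\lceil W^2D^*/\varepsilon\rceil .$$
Then $\nu_t\le2$ and $\mathbb E\sum_t\nu_t\le38W\,\mathrm{OPT}$.

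Cut time into *segments*. A segment ends as soon as its sum of $\nu_t$ reaches $M$, or at time $T$. The segments do not depend on $\theta$. Each has sum at most $M+2$, and the expected number of boundaries between segments is at most $38W\,\mathrm{OPT}/M$.

The *segment problem* on a segment $(a,b]$ is the following.

* Start with the hole set $S_a$.
* At step $t$, remove $\sigma_t$. Then, while there are fewer than $r$ holes, choose a cached page other than $\sigma_t$ and evict it. Each such choice is a *decision*.
* If $b<T$, finish by paying to move to $S_b$.

Concatenating solutions gives a feasible policy whose cost is at most the sum of their costs. The sets $S_b$ are only intermediate states, so they need not be feasible.

Consider the solution that always evicts a page of $Z'_t$. Between requests to a page it pays for that page at most once, including the final move. If it does pay, so does the path $S_a,Z'_a,\dots,Z'_b$, followed by $S_b$ when $b<T$. By Lemma 7, the expected total cost of these solutions is at most
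$$\mathbb E\,\mathrm{cost}(Z')+WD^*\cdot\frac{38W\,\mathrm{OPT}}M\le(1+O(\varepsilon))\mathrm{OPT}.\tag{9}$$

Now put $Q=\lceil W^2M^2/\varepsilon\rceil^2$. In the *truncated* segment problem, only the first $Q$ decisions are free. Every later decision evicts the first page of $A_t$ that is not currently a hole.

**Lemma 8.** The truncated segment problems have online solutions of expected total cost $(1+O(\varepsilon))\mathrm{OPT}$.

*Proof.* Truncate the solutions used in (9). Fix a segment. Let $X$ be the set of pages of $S_a$ that are not requested in it, and put $N=(r-|X|)^+$.

Every solution keeps $X$ as holes. Once it has made a decision, it never has more than $r$ holes before the final move. So just before the final move, it has at most $N$ holes outside $X$.

A page evicted by a forced decision is either one of these $N$ holes or is requested later in the segment. In the second case the lazy policy $A$ also misses on that request. Hence there are at most $N+M+2$ forced decisions. Truncation also increases the cost of the final move by at most $WN$.

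Put $\Gamma=2N+M+2$, and let $h$ be the number of decisions of the untruncated solution. The added cost is at most
$$W\Gamma\,\mathbf 1[h>Q]\le W\Gamma\sqrt{h/Q}\le\frac{W(\Gamma^2+h)}{\sqrt Q}.$$

We have $N\le(r-|S_a|)^++|S_a\setminus X|$. The first term has second moment $O(\varepsilon^{-2})$ by (6). Over $\theta$, the second term is a sum of independent indicators, with mean at most $2(M+2)$ because $x$ is lazy. Thus $\mathbb E_\theta\Gamma^2=O(M^2)$.

Since $\mathrm{OPT}\ge1$, the expected number of segments is $O(W\,\mathrm{OPT})$. By (9), the expected sum of $h$ over segments is $O(\mathrm{OPT})$. The expected added cost is therefore $O(W^2M^2/\sqrt Q)\,\mathrm{OPT}=O(\varepsilon)\mathrm{OPT}$. ∎

### 5.3 Solving the truncated problems

A truncated segment problem is a Markov decision process with at most $Q$ decisions and at most $n$ actions per decision. Its state is everything generated so far, including the signals, the thresholds, and the histories of $x$ and $A$. A transition runs until the next free decision or the end of the segment. We can sample a transition using the sampler and copies of $x$ and $A$. Total costs lie in $[0,C]$, where $C=3nTW$.

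Apply sparse sampling [KMN]. For each action, average $m$ independent samples of the transition cost plus the recursively estimated value of the next state. Estimate the value of a state by the minimum of these averages.

Let $\delta_q$ be the supremum, over states with $q$ free decisions left, of the expected largest error in an action value. Put $\delta_0=0$. Each average has bias at most $\delta_{q-1}$ and standard deviation at most $C/\sqrt m$. Hence
$$\delta_q\le\delta_{q-1}+nC/\sqrt m .$$
Take $m=\lceil2QnC/\varepsilon\rceil^2$. Choosing the action with the smallest estimate then loses at most $2\delta_Q\le\varepsilon$ in expected optimal cost-to-go.

Our algorithm runs $x$, $A$ and $S$ on the real signals and makes each free decision in this way. The losses add over decisions, and every decision costs at least 1. By Lemma 8, its expected cost ALG satisfies
$$\mathrm{ALG}\le(1+O(\varepsilon))\mathrm{OPT}+\varepsilon\,\mathrm{ALG}.$$

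Each decision uses $O((nm)^Q)$ transitions, and $Q=2^{O(W/\varepsilon)}$. With Theorem 4, the total time is $(nT)^{2^{O(W/\varepsilon)}}$. Rescaling $\varepsilon$ proves Theorem 1. ∎

## 6. Proof of Theorem 3

Notation in this section is independent of Sections 3–5. It is convenient to start with no holes at time 0 and pay for all holes. This can only increase a policy's cost. The optimum becomes $\mathrm{OPT}'$, with $1\le\mathrm{OPT}'\le\mathrm{OPT}+nW$. Let $z$ be a deterministic optimal policy that gives up a hole only when it is requested.

### 6.1 Flows

A *node* is a pair (time, state) of positive probability. Let $V_t$ be the random node at time $t$, let $V_0$ be a fixed root, and let $\sigma(v)$ be the page requested at node $v$.

For nonnegative numbers $x_p(v)$ that vanish at the root, put
$$x^-_p(v)=\mathbb E[x_p(V_{t-1})\mid V_t=v].$$
Call $x$ a *flow* if $x_p(v)=0$ for $p=\sigma(v)$ and $x_p(v)\ge x^-_p(v)$ for all other $p$. Its cost is
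$$c(x)=\mathbb E\sum_t\sum_{p\ne\sigma_t}w_p\,(x_p-x^-_p)(V_t)=\mathbb E\Bigl[\sum_t w_{\sigma_t}x^-_{\sigma_t}(V_t)+\sum_p w_p\,x_p(V_T)\Bigr],\tag{10}$$
where the second equality follows by telescoping. The constraints and the cost are linear and have polynomial size.

Let $X_t\in[0,1]^n$ be any online process with $X_0=0$ and $X_t(\sigma_t)=0$. Define $x_p(v)$ as the expected total increase of $X(p)$ since the last request to $p$, given $V_t=v$. By the Markov property, $x$ is a flow. Its cost equals the expected cost of $X$, and $x_p(v)\ge\mathbb E[X_t(p)\mid V_t=v]$. We call it the *flow of $X$*.

The flow of $z$ is $x^z_p(v)=\Pr[p\in z_t\mid V_t=v]$.

### 6.2 A certificate that can be rounded

Fix a guess $\Gamma$ and a flow $x$ with $c(x)\le\Gamma$. Define
$$K(v)=\{p:x_p(v)\ge\tfrac1{32}\},\qquad K'(v)=\{p:x_p(v)\ge\tfrac1{16}\},\qquad M(v)=K(v)\setminus K'(v).$$
Call a non-root node $v$ *needy* if $|K(v)|<r$. For such a node put $D(v)=r-|K'(v)|$ and $a(v)=\lfloor\log_2D(v)\rfloor$. Note that $|M(v)|<D(v)$.

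We will evict all of $K(v)$, and cover the remaining demand using a separate flow for each value of $a$.

Let $\Pi(x)$ be the set of flows $x'$ for which there exist flows $x^0,\dots,x^{\lfloor\log_2r\rfloor}$ of total cost at most $660\Gamma$, and numbers $y_p(v)$, such that at every needy node
$$0\le y_p(v)\le\min\{x'_p(v),\,x^{a(v)}_p(v)\},\qquad\sum_{p\notin K(v)}y_p(v)+2\sum_{p\in M(v)}x'_p(v)\ge\frac{D(v)}4.\tag{11}$$
This is a projection of a polyhedron of polynomial size. It depends on $x$ only through the sets $K(v)$ and $K'(v)$.

**Lemma 9.** If $\Gamma\ge\mathrm{OPT}'$, then $x^z\in\Pi(x)$.

*Proof.* **A slowly changing set.** Define $J_t$ as follows. A page belongs to it if $x_p(V_t)\ge1/16$, does not if $x_p(V_t)<1/32$, and otherwise keeps its status from time $t-1$. Thus $K'(V_t)\subseteq J_t\subseteq K(V_t)$.

We claim that the expected weight of insertions into $J$ is at most $32\Gamma$. This is Doob's upcrossing argument in reverse time. Fix $p$, and define $b_t\in\{0,1\}$ backwards from $b_{T+1}=0$. Set $b_t=1$ if $x_p(V_t)\ge1/16$, set $b_t=0$ if $x_p(V_t)<1/32$, and otherwise set $b_t=b_{t+1}$.

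Insertions of $p$ correspond to maximal runs of ones in $b$. Each run contributes at least $1/32$ to
$$\sum_t b_t\bigl(x_p(V_t)-x_p(V_{t-1})\bigr).$$
Since $b_t$ depends only on $V_t,\dots,V_T$, the Markov property lets us replace $x_p(V_{t-1})$ by $x^-_p(V_t)$ in expectation. Multiplying by $w_p$ and summing over $p$ gives at most $c(x)$, which proves the claim.

Put $L_t=z_t\setminus J_t$. Its insertions and deletions have expected total weight at most $2(\Gamma+32\Gamma)=66\Gamma$.

**Splitting $L_t$ into layers.** Let class $j$ consist of the pages with weight in $(2^{j-1},2^j]$. Let $n_j$ be the number of class-$j$ pages in $L_t$. Divide $(0,|L_t|]$ into consecutive intervals $I_j$ of lengths $n_j$, heaviest class first. For a class-$j$ page $p\in L_t$, put
$$X^a_t(p)=\frac{\text{length}\bigl(I_j\cap(2^{a-1},2^a]\bigr)}{n_j}.$$
Put $X^a_t(p)=0$ for $p\notin L_t$.

Consider inserting one page $p$ of class $j$, and measure changes in $\ell_1$, summed over all $a$.

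* The new page changes by at most 1, and each of the $n_j$ old pages of its class by at most $2/(n_j+1)$.
* The interval of each lighter class shifts by one, for a total change of at most 2 in that class.
* Heavier classes do not change.

The weighted change is at most $5\cdot2^j\le10w_p$. Deletions are symmetric. So the flows $x^a$ of the processes $X^a$ have total cost at most $660\Gamma$.

**Checking (11).** Suppose $V_t=v$ is needy. Write $a=a(v)$ and $q=|z_t\cap M(v)|$. Then $|L_t|\ge D(v)-q\ge2^a-q$, so $\sum_pX^a_t(p)\ge2^{a-1}-q$. At most $q$ pages of $L_t$ lie in $K(v)$. Hence
$$\sum_{p\notin K(v)}X^a_t(p)+2q\ge2^{a-1}\ge D(v)/4 .$$
Put $y_p(v)=\mathbb E[X^a_t(p)\mid V_t=v]$. Since $X^a_t\le z_t$, taking conditional expectations gives (11) with $x'=x^z$. ∎

We now find a flow $x$ with $c(x)\le\Gamma$ and $x\in\Pi(x)$. We use the following form of the ellipsoid method [GLS]. Suppose a polynomial-time routine either accepts a given point or returns a violated linear inequality, whose bit length is bounded by a fixed polynomial in the instance size. Then in polynomial time we obtain either an accepted point or a set of returned inequalities with no common solution.

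Our routine first checks that $x$ is a flow with $c(x)\le\Gamma$. It then tests $x\in\Pi(x)$ by linear programming. If this test fails, a basic Farkas certificate gives an inequality that is valid on $\Pi(x)$ and violated by $x$. Its length is bounded in terms of the description of $\Pi(x)$ alone.

When $\Gamma\ge\mathrm{OPT}'$, Lemma 9 shows that $x^z$ satisfies every returned inequality. So some point is accepted. Trying $\Gamma=1,2,4,\dots$ succeeds with $\Gamma\le2\,\mathrm{OPT}'$.

For the accepted flow, take the witnesses $x^a$ and $y$ in (11) with $x'=x$. Since $\sum_{p\in M(v)}x_p(v)\le D(v)/16$, at every needy node
$$\sum_{p\notin K(v)}y_p(v)\ge\frac{D(v)}8,\qquad y_p(v)<\frac1{32}\ \ \text{for }p\notin K(v),\qquad y_{\sigma(v)}(v)=0.\tag{12}$$

### 6.3 Rounding

Let $\widehat K_t$ be the set of pages that have belonged to $K(V_s)$ at some time $s\le t$ since their last request. We also maintain sets $F^a$, initially empty, with $|F^a|\le2^{a+1}$. The hole set is $\widehat K_t\cup\bigcup_aF^a$.

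On reaching node $v$, remove $\sigma(v)$ and $K(v)$ from every $F^a$. If $v$ is not needy, $K(v)$ already supplies $r$ holes.

Otherwise let $a=a(v)$. Let $q_p(v)$ be the probability that $p\in F^a$ at this moment, given $V_t=v$. Assume for now that we have estimates $\tilde q_p(v)$ with error at most $\delta=1/(n(T+n))$. Call a page $p\notin K(v)$ *open* if $\tilde q_p(v)\le32y_p(v)+\delta$.

The other pages outside $K(v)$ satisfy $y_p(v)<q_p(v)/32$. Their $y$-values therefore sum to at most $2^{a+1}/32\le D(v)/16$. By (12), the open pages have total $y$-value
$$Y\ge D(v)/16\ge2^{a+1}/32.$$

Sample exactly $2^{a+1}$ distinct open pages, including $p$ with probability $2^{a+1}y_p(v)/Y\le32y_p(v)<1$. To do this, lay out intervals of these lengths and intersect them with a uniformly shifted integer grid. Add sampled pages to $F^a$ until it has size $2^{a+1}$.

Now $F^a$ avoids $\sigma(v)$ and $K(v)$, and it has more than $D(v)\ge r-|K(v)|$ pages. So the policy is feasible.

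By induction on $t$, at the end of each step and for every $a$,
$$\Pr[p\in\widehat K_t\mid V_t=v]\le32\,x_p(v),\qquad\Pr[p\in F^a\mid V_t=v]\le64\,x^a_p(v)+2\delta.\tag{13}$$
Before any insertions at $v$, these bounds follow from the Markov property and the flow constraints. A page inserted into $\widehat K$ has $32x_p(v)\ge1$. An open page ends in $F^{a(v)}$ with probability at most $q_p(v)+32y_p(v)\le64y_p(v)+2\delta$, and $y_p(v)\le x^{a(v)}_p(v)$. This proves (13).

The hole set loses a page only when that page is requested, because any other page removed from $F^a$ lies in $\widehat K$. Its cost therefore equals the total weight of its misses plus the weight of its final holes. By (13) and the second expression in (10), its expected cost is at most
$$32\,c(x)+64\sum_a c(x^a)+2\delta\,n(T+n)W=O(\Gamma)+2W .$$

It remains to compute the estimates. We do this before the run, in order of time. For a node $v$, sample a path ending at $v$ from the reversed chain, and run the already defined policy along it. By Hoeffding's inequality, polynomially many samples make all estimates accurate with probability at least $1-1/(nT)$.

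If inaccurate estimates make a step impossible, evict every page except the requested one. Every run costs at most $nTW$, so inaccurate estimates add at most $W$ in expectation. Since $\Gamma\le2(\mathrm{OPT}+nW)$, Theorem 3 follows. ∎

## References

[BBN] N. Bansal, N. Buchbinder, J. Naor. A primal-dual randomized algorithm for weighted paging. *J. ACM*, 2012.

[BCKPV] N. Bansal, C. Coester, R. Kumar, M. Purohit, E. Vee. Learning-augmented weighted paging. SODA 2022.

[CC] S. Chawla, D. Christou. Stochastic weighted caching with per-request predictions. arXiv:2610.16045, 2026.

[CCG] S. Cetin, Y. Chen, D. A. Goldberg. Online stochastic packing and combinatorial allocation with general correlations. arXiv:2508.13458, 2025.

[CFLP] R. Carr, L. Fleischer, V. Leung, C. Phillips. Strengthening integrality gaps for capacitated network design and covering problems. SODA 2000.

[CT] C. Coester, A. Tudose. Markov metrical task systems. arXiv:2611.37867, 2026.

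[FNT] Y. Fairstein, J. Naor, T. Tsachor. Distributional online weighted paging with limited horizon. APPROX 2024.

[GLS] M. Grötschel, L. Lovász, A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.

[JPS] Z. Jiang, D. Panigrahi, K. Sun. Online algorithms for weighted paging with predictions. ICALP 2020.

[KMN] M. Kearns, Y. Mansour, A. Ng. A sparse sampling algorithm for near-optimal planning in large Markov decision processes. *Machine Learning*, 2002.

[KPR] A. Karlin, S. Phillips, P. Raghavan. Markov paging. FOCS 1992.

[LPR] C. Lund, S. Phillips, N. Reingold. Paging against a distribution and IP networking. *JCSS*, 1999. Preliminary version in FOCS 1994.

[PV] C. Pabbaraju, A. Vakilian. New and improved bounds for Markov paging. ICALP 2025.

[V] A. Vakilian. Tight lower bounds for distributional paging. arXiv:2610.40824, 2026.

[ZJ] J. Zhang, P. Jaillet. Efficient online mirror descent stochastic approximation for multi-stage stochastic programming. arXiv:2506.15392, 2025.
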